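\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
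\newcommand{\cH}{\mathcal{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\tL}{\widetilde{L}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tw}{Tw}

\title{Arithmetic Monodromy for Orbit Closures\\of Translation Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $\GL_2^+(\R)$-orbit closure of translation surfaces of rank at least two has arithmetic monodromy on its tangent bundle, whatever its field of definition. Thus the thin monodromy of nonarithmetic Teichm\"uller curves has no counterpart in higher rank. The proof uses no classification of orbit closures. As corollaries we obtain a local--global principle for components of loci of cyclic covers, and we show that a nonarithmetic orbit closure of higher rank realizes every period class of positive area in its tangent space.
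\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By \cite{EM,EMM,Fil16}, the $\GL_2^+(\R)$-orbit closure of a translation surface is an algebraic variety $\cM$ that is linear in period coordinates. Questions about the covers of a surface, or about the homology classes of its cylinders, depend in addition on the monodromy of $\cM$. For example, Aulicino, Calderon, Matheus, Salter and Schmoll \cite{ACMSS} classify the components of loci of cyclic covers over a stratum, and compute their Siegel--Veech constants, from the orbits of the homological monodromy group. Their analysis rests on the fact that this group contains a congruence subgroup.

For a general orbit closure, the Zariski closure of the monodromy on the tangent bundle was determined in \cite{Fil17,EFW}. A Zariski dense group of integral matrices can still be \emph{thin}, that is, of infinite index in the ambient arithmetic group. This happens for every nonarithmetic Teichm\"uller curve. The main result of this paper is that it never happens in rank two or more.

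We fix notation. Let $\cM$ be an orbit closure in a stratum with labeled zeros, let $(X,\omega)\in\cM$, and let $\Sigma$ be the set of zeros. Let $k\subset\R$ be the field of definition of $\cM$, a totally real number field \cite{Wr14,Fil16}, with ring of integers $\cO_k$. The tangent space of $\cM$ is the complexification of a subspace $T\subset H^1(X,\Sigma;k)$. Write $p$ for the projection to absolute cohomology and set
\[
V=p(T),\qquad K=T\cap\ker p.
\]
The intersection form is symplectic on $V$ \cite{AEM}, and $r=\frac12\dim V$ is the \emph{rank} of $\cM$. Let
\[
\bG\cong\Sp(V)\ltimes\Hom(V,K)
\]
be the group of automorphisms of $T$ that are trivial on $K$ and symplectic on $V$. Let $\bG(\cO_k)$ be the stabilizer in $\bG(k)$ of $T\cap H^1(X,\Sigma;\cO_k)$. We denote the monodromy groups of $\cM$ on $T$ and on $V$ by
\[
\Gamma_T\leq\bG(\cO_k)\qquad\text{and}\qquad\Gamma\leq\Sp(V).
\]

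\begin{maintheorem}\label{thm:main}
If $\cM$ has rank $r\geq2$, then $\Gamma_T$ has finite index in $\bG(\cO_k)$. In particular, $\Gamma$ is commensurable with $\Sp(2r,\cO_k)$, and so is an irreducible lattice in $\Sp(2r,\R)^{[k:\Q]}$.
\end{maintheorem}

\begin{remark}
The hypothesis on the rank cannot be dropped. For a Teichm\"uller curve with $k\neq\Q$, the group $\Gamma$ is discrete in $\SL_2(\R)$ and $\SL_2(\cO_k)$ is not. We make no claim about orbit closures of rank one, nor about the summands of $H^1(X)$ other than $V$ and its Galois conjugates.
\end{remark}

\para{Earlier work}
For components of strata of Abelian differentials much more precise results are known. The hyperelliptic case goes back to A'Campo \cite{AC}. Avila--Matheus--Yoccoz \cite{AMY} and Guti\'errez-Romo \cite{GR} computed the Rauzy--Veech groups in their proof of Zorich's conjecture. Calderon--Salter \cite{CS} found the monodromy in the mapping class group for non-hyperelliptic components of genus at least five, and \cite{ACMSS} treats relative homology in every genus. These proofs exhibit explicit generators.

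For an arbitrary orbit closure, Wright \cite{Wr14} proved that $\Gamma$ acts irreducibly and Filip \cite{Fil17} that it is Zariski dense in $\Sp(V)$. Eskin--Filip--Wright \cite{EFW} determined the algebraic hull of the whole tangent bundle. To our knowledge these were the strongest general results. Theorem~\ref{thm:main} applies equally to the gothic locus \cite{MMW}, to the nonarithmetic loci of \cite{EMMW}, and to any higher rank orbit closure not yet discovered.

\para{Components of loci of covers}
Let $\Lambda\subset H^1(X;\Z)$ be the lattice of integral classes in the span of the Galois conjugates of $V$. By \cite{Wr14}, the trace identifies $V$ with $\Lambda\otimes\Q$. A class $\alpha\in\Lambda$ defines a $\Z$-cover of $X$, and its reductions define $\Z/d\Z$-covers. The components of the corresponding loci of covers over $\cM$ are the monodromy orbits of these classes.

\begin{maincor}\label{cor:covers}
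Suppose that $r\geq2$.
\begin{enumerate}
\item There is an integer $\ell\geq1$ such that $\Gamma$ contains every element of $\Sp(V)$ that preserves $\Lambda$ and acts trivially on $\Lambda/\ell\Lambda$.
\item The $\Z$-covers defined by $\alpha,\beta\in\Lambda$ lie in the same component if and only if, for every $d\geq 1$, their quotient $\Z/d\Z$-covers lie in the same component.
\end{enumerate}
\end{maincor}

For strata one may take $\ell=2$, and this is the input to the orbit counts of \cite{ACMSS}.

\para{Periods}
Kapovich \cite{Kap} showed that a lattice acting on period classes can be used to decide which classes come from Abelian differentials. Theorem~\ref{thm:main} makes this idea available for orbit closures. A class in $T_\C$ is \emph{realized} if it is the period class of a point of the universal cover of $\cM$.

\begin{maincor}\label{cor:periods}
Suppose that $r\geq2$. If $k\neq\Q$, then every class of positive area in $T_\C$ is realized. If $k=\Q$, then almost every class of positive area in $V_\C$ is the projection of a realized class.
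\end{maincor}

\para{Notable aspects of the proof}
Twists in cylinders give transvections in $\Gamma$. Transvections alone can generate a thin group. Arithmeticity follows once $\Gamma$ also contains a unipotent element of short root type, together with enough of its multiples by elements of $k$. This criterion is due to Venkataramana \cite{Ven}; see also \cite{SV}, and \cite{HM,Bon} for applications to individual origamis. The difficulty is to produce such elements without knowing what $\cM$ looks like.

We start from a horizontally periodic surface whose core curves span a Lagrangian $L\subset V$, and we make as many horizontal saddle connections short as we can. These span a hyperplane $F\subset L$. We then push the heights of some cylinders through zero. The short saddle connections survive and force the new surface to be periodic again, with the same $L$. A maximum principle shows that repeating this move produces infinitely many cylinder decompositions, while algebraicity shows that there are only finitely many up to monodromy. The result is an element of $\Gamma$ that fixes $F$ and moves a core curve within $L$. Conjugating a transvection by its powers yields the short root element.

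Each choice of $F$ controls coefficients only in a subfield of $k$, since the degenerate surface may be disconnected. We show that these subfields all agree, and a Perron--Frobenius argument in the style of Thurston and Veech identifies them with $k$.

Collapsing cylinders, and continuing past the collapse, are techniques from \cite{MW,AW}. Our periodicity criterion adapts Wright's proof of complete periodicity in rank one \cite{Wr15}. The recurring sequence of cylinder decompositions is similar to the one found by Hooper and Weiss on the Arnoux--Yoccoz rel ray \cite{HW}.

\para{Organization}
Part~\ref{part:setup} collects background. Part~\ref{part:flat} contains the flat geometry and produces the short root elements. Part~\ref{part:arith} identifies their coefficients and proves the results above. We assume $r\geq2$ throughout.

\part{Preliminaries and setup}\label{part:setup}

\section{Cylinders and transvections}\label{sec:prelim}

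\subsection{Conventions}

We replace $\cM$ by its normalization, a connected complex orbifold that is properly immersed in the stratum. Over the universal cover $\tM$ the tangent local system is trivial, so each point has periods $\omega=x+iy$ with $x,y\in T_\R$. Since $\cM$ is closed and linear, a path of marked surfaces that starts in $\tM$ and has periods in $T_\C$ stays in $\tM$.

Write $\pair{\cdot,\cdot}$ for the intersection form and its pullback to relative cohomology, so that the area is $\pair{x,y}$. An oriented curve $\gamma\subset X\setminus\Sigma$ has a dual class $\gamma^*\in H^1(X,\Sigma;\Z)$, with $\pair{v,\gamma^*}=v(\gamma)$. Define $[\gamma]\in V$ by
\[
\pair{v,[\gamma]}=v(\gamma)\qquad\text{for all }v\in V.
\]
This is the symplectic projection of $p(\gamma^*)$ to $V$. Hence $p(\sum t_i\gamma_i^*)=\sum t_i[\gamma_i]$ whenever $\sum t_i\gamma_i^*\in T_\R$.

\subsection{Unipotent elements}

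Identify $\mathfrak{sp}(V)$ with $\Sym^2V$ by letting $uv$ act as
\[
z\longmapsto\tfrac12\big(\pair{z,u}v+\pair{z,v}u\big).
\]
Let $\cU$ be the set of nilpotent $N\in\mathfrak{sp}(V)$ such that $\exp(nN)\in\Gamma$ for some integer $n\geq1$. It is invariant under $\Gamma$ and under multiplication by rational numbers. For nonzero $v\in V$, set
\[
H(v)=\{u\in v^\perp\mid uv\in\cU\}.
\]
We will often use that a $\Q$-vector space containing the values of a polynomial at all integers also contains its coefficients.

\begin{lemma}\label{lem:unip}
Let $L\subset V$ be isotropic, let $v\neq0$, and let $N\in\cU$.
\begin{enumerate}
\item The sets $\cU\cap\Sym^2L$ and $H(v)$ are $\Q$-vector spaces.
\item If $Nv=0$, then $NH(v)\subset H(v)$.
\item If $NL\subset L$, then $\exp N$ preserves $\cU\cap\Sym^2L$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Lie algebras $\Sym^2L$ and $v\cdot v^\perp$ consist of nilpotent elements and are at most two-step nilpotent. If $A,B$ lie in one of them and $\exp A,\exp B\in\Gamma$, then $\exp[A,B]\in\Gamma$, and so
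\[
\exp(2A+2B)=\exp(2A)\exp(2B)\exp(-2[A,B])\in\Gamma.
\]
This proves (1). For (2) and (3), the elements $\exp(nmN)\in\Gamma$ with $m\in\Z$ preserve the space in question, and they depend polynomially on $m$.
\end{proof}

\subsection{Cylinder deformations}

Two cylinders on a surface in $\tM$ are \emph{equivalent} if the vectors $[\gamma]$ of their core curves are proportional. Equivalent cylinders are parallel. We orient their core curves in the same direction, so that the ratio of the vectors is the ratio of the circumferences. Parts (1)--(4) below are due to Wright \cite[\S\S3--8]{Wr15}, and part (5) to Smillie and Weiss \cite{SW}.

\begin{theorem}\label{thm:background}
Consider an equivalence class of cylinders with core curves $\gamma_i$, heights $h_i$ and circumferences $w_i$.
\begin{enumerate}
\item The \emph{standard twist} $\sum h_i\gamma_i^*$ lies in $T_\R$.
\item The space $R=\{(t_i)\mid\sum t_iw_i\gamma_i^*\in T_\R\}$ is defined over $\Q$.
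\item The ratios $w_i/w_1$ generate $k$.
\end{enumerate}
Moreover, the following hold.
\begin{enumerate}
\setcounter{enumi}{3}
\item There is a horizontally periodic surface in $\tM$ whose horizontal core curves span a Lagrangian of $V$, and on which every $v\in T$ vanishing on these curves is a combination of their dual classes.
\item Every horocycle orbit closure contains a horizontally periodic surface.
\end{enumerate}
\end{theorem}

By (1) and (2), the space $R$ contains a vector $(m_i)$ of positive integers. Twisting in this direction closes up to a loop in $\cM$. After replacing $(m_i)$ by a multiple, we get an element of $\Gamma_T$ acting by
\begin{equation}\label{eqn:twist}
v\longmapsto v+\sum m_i\,v(\gamma_i)\gamma_i^*.
\end{equation}
On $V$ this is $\exp(\sum m_i[\gamma_i]^2)$. Consequently,
\begin{equation}\label{eqn:transvection}
\text{for every core curve $\gamma$ there is $a\in k^\times$ with }a[\gamma]^2\in\cU.
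\end{equation}

\subsection{Cells and rays}

For a Lagrangian $L\subset V$, put $\tL=T\cap p^{-1}(L)$. For a horizontally periodic surface $X$ with core curves $\gamma_i$, let $\Tw(X)$ be the intersection of $T$ with the span of the $\gamma_i^*$. Then $y=\sum h_i\gamma_i^*\in\Tw(X)_\R$. We call $X$ \emph{$L$-stable} if the $[\gamma_i]$ span $L$ and $\Tw(X)=\tL$. Such a surface exists for some $L$, by Theorem~\ref{thm:background}(4).

Let $X$ be $L$-stable. We call its horizontal saddle connections \emph{edges}, and orient them to the right. An edge $e$ vanishes on $\tL$, so there is a vector $[e]\in L$ with $v(e)=\pair{v,[e]}$ for all $v\in T$. The vector $[\gamma_i]$ is the sum of the $[e]$ along either boundary of the cylinder.

The \emph{cell} of $X$ is the family in $\tM$ of surfaces with the same cylinder diagram and with periods $(x,y)\in T_\R\times\tL_\R$, where all edge lengths and heights are positive. Applying Theorem~\ref{thm:background}(1) throughout the cell shows that $\tL$ is the direct sum of its subspaces supported on single equivalence classes. The edge lengths depend only on the functional $\pair{x,\cdot}|_L$, which ranges over the interior of the pointed polyhedral cone
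\[
P=\{c\in L_\R^*\mid c([e])\geq0\text{ for every edge }e\}.
\]

\begin{definition}
A \emph{ray} of the cell is a functional $c\in L^*$ spanning an extreme ray of $P$. We regard positive multiples as the same ray. An edge is \emph{short} if $c([e])=0$ and \emph{long} otherwise. A horizontal cylinder is \emph{narrow} if $c([\gamma])=0$ and \emph{wide} otherwise. For a wide cylinder, put $\hat\gamma=[\gamma]/c([\gamma])$. A vector $w\in V$ is \emph{dual to $c$} if $\pair{w,\cdot}|_L=c$.
\end{definition}

A nonzero element $c\in P$ is extreme exactly when the vectors of its short edges span the hyperplane $F_c=\ker c$. Since the rays generate $P$, every edge is long for some ray.

\begin{lemma}[Periodicity criterion]\label{lem:periodic}
Let $X\in\tM$ have $y\in\tL_\R$. Suppose that every $v\in T$ vanishing on the horizontal saddle connections of $X$ lies in $\tL$. Then $X$ is horizontally periodic. If $y$ lies in no proper subspace of $\tL_\R$ defined over $k$, then $X$ is $L$-stable.
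\end{lemma}

\begin{proof}
Choose horocycle translates $X_n$ of $X$ converging in $\cM$ to a horizontally periodic surface $Z$. For large $n$, identify the cohomology of $Z$ with that of $X_n$, and hence of $X$, using a period chart. The horizontal saddle connections of $X_n$ have constant lengths, so along a subsequence they are represented on $Z$ by chains of horizontal saddle connections. The standard twist of each horizontal class on $Z$ vanishes on these chains, and so lies in $\tL_\R$. Therefore $[\gamma]\in L$ for every horizontal core curve $\gamma$ of $Z$, and $y(\gamma)=0$.

The cylinders of $Z$ thus persist as \emph{horizontal} cylinders on $X_n$, and the area outside them tends to zero. The horocycle flow preserves the area covered by horizontal cylinders, so $X$ is horizontally periodic.

Finally, $\Tw(X)$ vanishes on horizontal saddle connections, so $\Tw(X)\subset\tL$. Its real span contains $y$, which gives equality under the last hypothesis. Then $L=p\Tw(X)$ lies in the span of the $[\gamma_i]$, and each $[\gamma_i]$ lies in $L$ by Theorem~\ref{thm:background}(1).
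\end{proof}

\part{Flat geometry}\label{part:flat}

\para{Outline of Part~\ref{part:flat} (Sections \ref{sec:finite}--\ref{sec:walls})}
\begin{itemize}
\item In Section~\ref{sec:finite} we show that there are finitely many cells up to monodromy.
\item In Section~\ref{sec:limit} we attach a degenerate surface and a number field to each ray.
\item In Section~\ref{sec:walls} we pass from cell to cell while keeping a ray fixed, and obtain short root elements.
\end{itemize}
For the Lagrangian $L$ under consideration we write
\[
\cN=\cU\cap\Sym^2L.
\]

\section{Finiteness of cells}\label{sec:finite}

\begin{proposition}\label{prop:finite}
The deck group of $\tM\to\cM$ has finitely many orbits on the set of all cells.
\end{proposition}

\begin{proof}
The number $s$ of horizontal cylinders is bounded, so we may fix it. Let $\overline\cH$ be the closure of the stratum in the Hodge bundle over $\overline{\cM}_{g,n}$, with the zeros marked. Let $\cB\subset\overline\cH$ be the locally closed algebraic set of stable differentials that have exactly $s$ nodes, simple poles at all nodes, and zeros of the prescribed orders at the marked points.

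We use the standard plumbing coordinates near $\cB$; see \cite{BCGGM,BDG}. They consist of the periods on the complement of the $s$ pinched curves $\gamma_i$, together with
\[
q_i=\exp\big(2\pi\sqrt{-1}\,\omega(\beta_i)/\omega(\gamma_i)\big),
\]
where $\beta_i$ crosses the $i$th cylinder. The set $\cB$ is $\{q=0\}$. As usual, these are coordinates on local orbifold covers.

By Filip's theorem \cite{Fil16}, the closure of $\cM$ in $\overline\cH$ is algebraic. Let $Z$ be the preimage of $\cB$ in its normalization. Let $Z^+\subset Z$ be the locus where the periods around all nodes are real. This is a semialgebraic set, so it has finitely many connected components. We will associate one of them to each cell.

Fix a cell and a point $c_0$ in the interior of its cone $P$. Consider the classes $\omega\in T_\C$ for which $c=\pair{\omega,\cdot}|_L$ lies in a small complex ball about $c_0$ and all $|q_i|$ are small. They define a connected family in $\cM$ that meets the cell.

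The periods on the complement of the core curves are determined by $c$, since this complement retracts to the union of the edges. For fixed $c$, the class $\omega$ ranges over an open subset of a coset of $\tL_\C$. Recall that $\tL$ splits over the equivalence classes, and that ratios of circumferences within a class are constant. By Theorem~\ref{thm:background}(2), the point $q$ therefore ranges over the small elements of a coset $u(c)\mathbb T$. Here $\mathbb T\subset(\C^*)^s$ is an algebraic subtorus independent of $c$, and $u$ is holomorphic. The closure $\overline{\mathbb T}$ contains $0$, because the moduli of the cylinders give a positive tangent vector.

The closure of our family is thus a product of the ball with the germ of the toric variety $\overline{\mathbb T}$ at $0$. Its dimension is $r+\dim\tL=\dim\cM$, so it is an entire local branch of the closure of $\cM$. The normalization of this branch has exactly one point over each $(c,0)$. We obtain a continuous map
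\[
\iota\colon\operatorname{int}P\longrightarrow Z^+,
\]
and near each point of the image, $Z$ is parametrized by complex $c$. The periods around the nodes are the numbers $c([\gamma_i])$, and the $[\gamma_i]$ span $L$. Hence the image of $\iota$ is open in $Z^+$.

It is also closed. If $\iota(c_n)$ converges in $Z$, then the corresponding stable differentials converge in $\cB$. Their circumferences stay bounded and their saddle connections stay bounded away from zero. So a subsequence of $c_n$ converges in $\operatorname{int}P$.

The image of $\iota$ is therefore a component of $Z^+$. If two cells give the same component, they determine the same branch at one of its points. Each cell contains the smooth surfaces of that branch on which the pinched curves have real periods. So the images of the two cells in $\cM$ meet. A cell is determined by any of its points, so the two differ by a deck transformation.
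\end{proof}

\section{The limit surface of a ray}\label{sec:limit}

\subsection{Statement of results}

Fix a cell, a point $(x,y)$ in it, and a ray $c$. Choose $x^*\in T_\R$ with $\pair{x^*,\cdot}|_L=c$. For $\eta>0$, let $X_\eta$ be the surface in the cell with periods $(x^*+\eta x,y)$.

As $\eta\to0$, the short edges shrink to points and the wide cylinders converge. Gluing the limiting wide cylinders along the long edges gives a closed translation surface $X^*$, possibly disconnected. We mark the endpoints of the edges on $X^*$, so that each component has a marked point.

\begin{proposition}[Transverse cylinders]\label{prop:transverse}
Let $\delta$ be a non-horizontal closed geodesic on $X^*$ that avoids the marked points. For small $\eta$ it is the core curve of a cylinder on $X_\eta$, and a nonzero multiple of $[\delta]$ is dual to $c$.
\end{proposition}

Closed geodesics are dense in the unit tangent bundle of a translation surface \cite{BGKT}, so every long edge is crossed by such a $\delta$. By \eqref{eqn:transvection}, there are then $w$ dual to $c$ and $b\in k^\times$ with $bw^2\in\cU$.

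Define a linear functional $c^2$ on $\Sym^2L$ by $c^2(uv)=c(u)c(v)$.

\begin{definition}[Field of a ray]
Let $k_c\subset k$ be the field generated by the numbers $b\,c^2(N)$, where $N\in\cN$, and $bw^2\in\cU$ with $w$ dual to $c$.
\end{definition}

This field does not change when $c$ is rescaled. It is immediate that
\begin{equation}\label{eqn:ratio}
c^2(N)/c^2(N')\in k_c\qquad\text{whenever }N,N'\in\cN\text{ and }c^2(N')\neq0.
\end{equation}

\begin{corollary}\label{cor:everyclass}
Every component of $X^*$ contains a cylinder from every wide equivalence class.
\end{corollary}

\begin{proposition}[Adjacent circumferences]\label{prop:PF}
If $\gamma$ and $\gamma'$ are the core curves of the cylinders on the two sides of a long edge, then $c([\gamma])/c([\gamma'])\in k_c$.
\end{proposition}

\subsection{Proofs}

\begin{proof}[Proof of Proposition~\ref{prop:transverse}]
The geodesic $\delta$ crosses a finite sequence of wide cylinders through the interiors of long edges. For small $\eta$ the same itinerary defines a cylinder on $X_\eta$, whose height is bounded below by some $h>0$.

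Let $\sigma_\eta$ be the standard twist of its equivalence class on $X_\eta$. Then $p(\sigma_\eta)=\lambda_\eta[\delta]$ with $\lambda_\eta\geq h$. The cylinders in the class are disjoint, and a saddle connection spends at least the height of a cylinder on each crossing of it. So for every short edge $e$,
\[
h\,\big|\pair{[\delta],[e]}\big|\leq|\sigma_\eta(e)|\leq\operatorname{length}(e)=O(\eta).
\]
The left side does not depend on $\eta$, so it is zero. Hence $[\delta]$ is orthogonal to $F_c$. It is not orthogonal to $L$, since $y(\delta)\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:everyclass}]
Let $\sigma$ be the standard twist of a wide class, so that $c(p\sigma)>0$. Take $\delta$ as in Proposition~\ref{prop:transverse} on the given component. Then $\sigma(\delta)=\pair{\sigma,[\delta]}$ is a nonzero multiple of $c(p\sigma)$. So $\delta$ crosses a cylinder of the class.
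\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:PF}]
Choose $\delta$ crossing the edge, and fix a small $\eta$. Let $\gamma_i$ be all the horizontal core curves of $X_\eta$. Let $\delta_j$ be the core curves in the equivalence class of $\delta$, oriented upward. By \eqref{eqn:twist}, there are positive integers $m_i,m'_j$ such that the operators
\[
Nv=\sum m_iv(\gamma_i)\gamma_i^*,\qquad N'v=\sum m'_jv(\delta_j)\delta_j^*
\]
preserve $T$ and induce elements of $\cU$. On $V$ we have $N\in\cN$ and $N'=bw^2$, with $w$ dual to $c$. Since $c(Nw)=c^2(N)$,
\[
N'Nw=-\lambda w,\qquad\text{where }\lambda=b\,c^2(N)\in k_c.
\]

Let $E_{ij}=\gamma_i^*(\delta_j)=-\delta_j^*(\gamma_i)\geq0$. Evaluate the last equation on the curves $\gamma_i$, using $w(\gamma_i)=c([\gamma_i])$. We find that $\big(c([\gamma_i])\big)_i$ is a nonnegative eigenvector, with eigenvalue $\lambda$, of the nonnegative integer matrix
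\[
E\operatorname{diag}(m')\,E^{\mathsf T}\operatorname{diag}(m).
\]
The nonzero entries of this matrix form a symmetric pattern, so it is a direct sum of irreducible blocks. Since $\delta$ crosses both $\gamma$ and $\gamma'$, these two curves belong to one block. On that block our eigenvector is nonzero, so it spans the one-dimensional Perron--Frobenius eigenspace. This eigenspace is defined over $\Q(\lambda)$.
\end{proof}

\section{Crossing walls}\label{sec:walls}

\subsection{Statement of results}

Fix a cell with Lagrangian $L$ and a ray $c$. Let $\phi\in L^*$ be a functional that is not constant on the vectors $\hat\gamma$ of the wide cylinders, and let $M$ be the largest value of $\phi(\hat\gamma)$.

\begin{proposition}[Maximum principle]\label{prop:wall}
There is another cell with the same Lagrangian $L$ and with the following properties.
\begin{enumerate}
\item The functional $c$ is one of its rays. Its short edges correspond bijectively to those of the original cell, with the same vectors $[e]$.
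\item It has a wide cylinder with $\phi(\hat\gamma)=M$ and a wide cylinder with $\phi(\hat\gamma)>M$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Short root elements]\label{prop:seed}
There are $f\in F_c$ and $u\in L\setminus F_c$ such that $\phi(f)\neq0$ and $uf\in\cN$.
\end{proposition}

\subsection{Proofs}

\begin{proof}[Proof of Proposition~\ref{prop:wall}]
Put $\psi=\phi-Mc$. Call a horizontal cylinder \emph{dropped} if it is wide and $\psi([\gamma])<0$. Call all the others \emph{kept}. The kept cylinders are the narrow ones and the wide ones with $\psi([\gamma])=0$. Both collections are unions of equivalence classes, so
\[
y=y_{\rm keep}+y_{\rm drop}\qquad\text{with }y_{\rm keep},y_{\rm drop}\in\tL_\R.
\]

\para{Step 1: a decomposition into rectangles}
Replacing $x^*$ by $x^*+ty$ shears $X^*$ and does not change $c$. So we may assume that $X^*$ has no vertical saddle connection. The vertical flow is then minimal on each component of $X^*$ \cite{Kea}, and each component contains a kept cylinder by Corollary~\ref{cor:everyclass}.

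A \emph{midline} is the closed geodesic at half the height of a kept cylinder. A \emph{prong} on $X_\eta$ is a vertical segment that runs up or down from a zero until it first meets a midline. A prong that starts into a kept cylinder reaches its midline at once. A prong that starts into a dropped cylinder shadows a vertical separatrix of $X^*$, which reaches a midline without meeting another marked point. Hence there is $\eta_0>0$ such that, for $0<\eta<\eta_0$, all prongs reach midlines without meeting zeros, and their itineraries do not depend on $\eta$. The endpoints of the prongs move affinely with $\eta$. After decreasing $\eta_0$, their order along the midlines is also constant.

The midlines and prongs cut $X_\eta$ into rectangles, glued in a pattern independent of $\eta$. Each vertical side of a rectangle consists of two prongs at one zero. We call the saddle connection joining these two zeros the \emph{crossing} of the rectangle. The widths of the rectangles are affine functions of $\eta$.

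We claim that a rectangle has width tending to zero if and only if its crossing is a short edge. One direction is clear. For the other, a crossing misses the midlines, so a non-horizontal crossing passes only through dropped cylinders. If its horizontal component tended to zero, it would converge to a chain of vertical saddle connections on $X^*$, which is impossible. So the crossing is an edge whose length tends to zero.

Conversely, every short edge is a crossing. Indeed, prongs cross only long edges, so a short edge lies in a single rectangle.

\para{Step 2: changing the heights}
For $y'=\sum h_i'\gamma_i^*\in\tL_\R$, assign to each prong the length
\[
\tfrac12h'_j+\sum h'_i.
\]
Here $j$ is the kept cylinder in which the prong ends, and the sum runs over the dropped cylinders that it crosses, with multiplicity. The two sides of each rectangle receive the same length, because this linear identity holds when all $h'_i$ are positive.

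These lengths are positive for every $y'$ in a neighborhood of the segment from $y$ to $y_{\rm keep}$. For such $y'$, regluing the rectangles with their old widths gives a surface $X'_\eta\in\tM$ with periods $(x^*+\eta x,y')$.

Choose $y'$ near $y_{\rm keep}$ so that $h'_i<0$ for every dropped cylinder, and so that $y'$ lies in no proper subspace of $\tL_\R$ defined over $k$. This is possible by perturbing $y_{\rm keep}-\varepsilon y_{\rm drop}$.

\para{Step 3: the new cell}
On $X'_\eta$ the midlines are still closed horizontal geodesics. The old short edges are still horizontal saddle connections, because they are crossings and $y'(e)=0$. Their vectors span $F_c$, and together with the vector of a wide midline they span $L$. By Lemma~\ref{lem:periodic}, the surface $X'_\eta$ is $L$-stable.

Varying $\eta$ changes only the widths of the rectangles, so all the $X'_\eta$ lie in one cell. Letting $\eta\to0$ shows that $c$ lies in its cone.

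Consider an edge of $X'_\eta$ and the first rectangle that it enters. If the width of this rectangle tends to zero, the edge is its crossing, an old short edge. Otherwise the length of the edge is bounded below, and the edge is long. So the short edges are exactly the old ones. They span $F_c$, so $c$ is a ray of the new cell. This proves (1).

A narrow cylinder is determined by its bottom boundary, which is a cycle of short edges in which consecutive edges are separated by a single upward prong. These cycles have not changed. So the narrow cylinders of the new cell are exactly the old ones, and their heights are the $h'_i$.

\para{Step 4: the maximum increases}
The midline of a wide kept cylinder gives a new cylinder with $\phi(\hat\gamma)=M$. Write $p(y')$ in terms of the new cylinders and in terms of the old ones, and apply $\psi$. The narrow cylinders contribute equally to the two expressions, and the old wide kept cylinders contribute zero. Therefore
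\[
\sum_{\text{new wide }\gamma}\operatorname{height}(\gamma)\,\psi([\gamma])=\sum_{\text{dropped }\gamma_i}h'_i\,\psi([\gamma_i])>0.
\]
So some new wide cylinder has $\psi([\gamma])>0$, that is, $\phi(\hat\gamma)>M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:seed}]
By part (2) of Proposition~\ref{prop:wall}, that proposition can be applied again to the new cell. We get an infinite sequence of cells with the same $L$, the same ray $c$ and the same short vectors. They contain wide cylinders $\delta_0,\delta_1,\dots$ for which $\phi(\hat\delta_n)$ is strictly increasing.

By Proposition~\ref{prop:finite}, there are finitely many orbits of cells equipped with a labeling of some edges and a choice of cylinder. So for some $n<m$ there is $g\in\Gamma$ that preserves $L$, fixes every short vector, and takes $[\delta_n]$ to $[\delta_m]$. In particular $g$ fixes $F_c$ pointwise. Writing $z=[\delta_n]$, we have
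\[
gz=\epsilon z+f,\qquad\epsilon=\frac{c([\delta_m])}{c([\delta_n])}>0,\qquad f=c([\delta_m])\,(\hat\delta_m-\hat\delta_n).
\]
Thus $f\in F_c$ and $\phi(f)\neq0$. By \eqref{eqn:transvection}, $az^2\in\cN$ for some $a\neq0$, and $g$ preserves $\cN$.

If $\epsilon=1$, then $a(z+tf)^2\in\cN$ for all $t\in\Z$. Hence $azf\in\cN$.

If $\epsilon\neq1$, then $u=z+f/(\epsilon-1)$ satisfies $gu=\epsilon u$, and
\[
az^2=au^2-\frac{2a}{\epsilon-1}\,uf+\frac{a}{(\epsilon-1)^2}\,f^2.
\]
The three terms are eigenvectors of $g$ with eigenvalues $\epsilon^2$, $\epsilon$ and $1$. These numbers have distinct minimal polynomials over $\Q$. For if $\epsilon^2$ were conjugate to $\epsilon$, squaring would permute the conjugates of $\epsilon$, and $\epsilon$ would be a root of unity. So a rational polynomial in $g$ isolates the middle term, which therefore lies in $\cN$. Rescaling $u$ completes the proof.
\end{proof}

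\part{Arithmeticity}\label{part:arith}

\para{Outline of Part~\ref{part:arith} (Sections \ref{sec:field}--\ref{sec:main})}
\begin{itemize}
\item In Section~\ref{sec:field} we compare the rays of one cell, and show that short root elements are available with all coefficients in $k$.
\item In Section~\ref{sec:main} we deduce Theorem~\ref{thm:main} and its corollaries.
\end{itemize}

\section{The field of coefficients}\label{sec:field}

\subsection{Statement of results}

Fix one cell, with Lagrangian $L$. For a ray $c$ and $f\in F_c$, define $\tau_{c,f}\in\SL(L)$ by $\tau_{c,f}(z)=z+c(z)f$. Set
\[
D_c=\{f\in F_c\mid\tau_{c,f}\text{ preserves }\cN\subset\Sym^2L\}.
\]

\begin{lemma}\label{lem:D}
Let $c$ be a ray.
\begin{enumerate}
\item If $f\in D_c$ and $az^2\in\cN$, then $a\,c(z)\,zf$ and $a\,c(z)^2f^2$ lie in $\cN$.
\item If $f\in F_c$ and $uf\in\cN$ for some $u\in L\setminus F_c$, then a nonzero multiple of $f$ lies in $D_c$.
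\item The set $D_c$ is a vector space over $k_c$.
\item The $k$-span of $D_c$ contains $\hat\gamma-\hat\gamma'$ for any two wide cylinders.
\end{enumerate}
\end{lemma}

\begin{proposition}\label{prop:field}
Every ray has $k_c=k$ and $D_c\neq0$.
\end{proposition}

\subsection{Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:D}]
We have $\tau_{c,f}\tau_{c,f'}=\tau_{c,f+f'}$, and $\tau_{c,tf}$ is polynomial in $t$. So $D_c$ is a $\Q$-vector space. Taking coefficients of $t$ in $a(z+t\,c(z)f)^2$ gives (1).

Let $f\in F_c$ be nonzero. Let $N\in\cN$, and let $N'=bw^2\in\cU$ with $w$ dual to $c$. Both $N$ and $N'$ annihilate $f$, so both preserve $H(f)$ by Lemma~\ref{lem:unip}(2). For $u\in H(f)\cap L$ we have
\[
N'u=-b\,c(u)\,w,\qquad NN'u\in L,\qquad c(NN'u)=-b\,c^2(N)\,c(u).
\]
It follows that $c(H(f)\cap L)$ is a vector space over $k_c$. It also follows that $b\,t\,c(u)\,wf\in\cU$ for every $t\in k_c$. The element $wf$ preserves $L$ and acts on it by $z\mapsto-\frac12c(z)f$. By Lemma~\ref{lem:unip}(3),
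\begin{equation}\label{eqn:Dline}
k_c\cdot b\,c(u)f\subset D_c\qquad\text{whenever }u\in L\text{ and }uf\in\cN.
\end{equation}
Taking $b\neq0$ proves (2).

Now let $f\in D_c$. Choose a wide cylinder and $a\neq0$ with $a\hat\gamma^2\in\cN$. By (1), we may take $u=a\hat\gamma$ in \eqref{eqn:Dline}. Since $ba=b\,c^2(a\hat\gamma^2)\in k_c^\times$, we get $k_cf\subset D_c$. This proves (3).

If (4) failed, some $\phi\in L^*$ would vanish on $D_c$ and have $\phi(\hat\gamma)\neq\phi(\hat\gamma')$. Proposition~\ref{prop:seed} and (2) would then give an element of $D_c$ on which $\phi$ does not vanish.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:field}]
Call two distinct rays \emph{neighbors} if some cylinder is wide for both. Every ray has a wide cylinder. Every edge is long for some ray, and then both adjacent cylinders are wide for that ray. Since the surface is connected, the graph of neighbors is connected. It has at least two vertices because $r\geq2$.

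\para{Step 1: if $c$ and $c'$ are neighbors, then $c'(D_c)\neq0$}
Let $\gamma$ be wide for both. The core curves span $L$, so there is a cylinder $\gamma'$ with
\[
c([\gamma])\,c'([\gamma'])\neq c'([\gamma])\,c([\gamma']).
\]
If $\gamma'$ is wide for $c$, the claim follows from Lemma~\ref{lem:D}(4).

Otherwise $\gamma'$ is narrow for $c$ and wide for $c'$. Lemma~\ref{lem:D}(4), applied to $c'$, gives $f\in D_{c'}$ with $c(f)\neq0$. By \eqref{eqn:transvection} and Lemma~\ref{lem:D}(1), a nonzero multiple of $f\,[\gamma']$ lies in $\cN$. Since $[\gamma']\in F_c$, Lemma~\ref{lem:D}(2) puts a nonzero multiple of $[\gamma']$ in $D_c$. As $c'([\gamma'])\neq0$, the claim follows again. In particular every $D_c$ is nonzero.

\para{Step 2: the fields $k_c$ coincide}
Let $c,c'$ be neighbors, and take $f\in D_c$ with $c'(f)\neq0$. By parts (1) and (3) of Lemma~\ref{lem:D}, there is $a\neq0$ such that $at^2f^2\in\cN$ for all $t\in k_c$. Applying \eqref{eqn:ratio} to $c'$ gives $t^2\in k_{c'}$. Squares span $k_c$ over $\Q$, so $k_c\subset k_{c'}$. By symmetry and connectivity, all the fields are equal. Call their common value $k'$.

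\para{Step 3: normalizing the rays}
Among the $z\in L$ with $az^2\in\cN$ for some $a\neq0$, choose one on which as many rays as possible are nonzero. We claim that no ray vanishes on $z$. Otherwise there are neighbors with $c(z)\neq0=c'(z)$. Take $f\in D_c$ with $c'(f)\neq0$. For all but finitely many $t\in\Q$, the vector $\tau_{c,tf}(z)$ is a better choice than $z$, a contradiction.

Multiply each functional $c$ by an element of $k^\times$ so that $c(z)=1$. This rescales $D_c$ and affects none of the conclusions above. For $f\in D_c$, both $az^2$ and $azf$ lie in $\cN$. So \eqref{eqn:ratio} gives
\begin{equation}\label{eqn:Drational}
c'(D_c)\subset k'\qquad\text{for all rays }c,c'.
\end{equation}

\para{Step 4: $k'=k$}
Let $\gamma$ be wide for two distinct rays $c$ and $c'$, and take $f\in D_c$ with $c'(f)\neq0$. Choose $a'\neq0$ with $a'[\gamma]^2\in\cN$. By Lemma~\ref{lem:D}(1), the elements $a'c([\gamma])\,[\gamma]f$ and $a'c([\gamma])^2f^2$ lie in $\cN$. Applying \eqref{eqn:ratio} to $c'$, we get
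\[
\frac{c'([\gamma])}{c([\gamma])\,c'(f)}\in k'.
\]
By \eqref{eqn:Drational}, it follows that $c'([\gamma])/c([\gamma])\in k'$.

So for each cylinder, the nonzero numbers $c([\gamma])$ all lie in one coset of $k'^\times$ in $k^\times$. By Proposition~\ref{prop:PF}, two cylinders that share an edge have the same coset. Since the surface is connected, all cylinders have the same coset. The ratio of the circumferences of two equivalent cylinders is $c([\gamma])/c([\gamma'])$ for any ray that makes them wide, so it lies in $k'$. Theorem~\ref{thm:background}(3) now gives $k'=k$.
\end{proof}

\section{Proofs of the main results}\label{sec:main}

\subsection{Absolute monodromy}

\begin{proposition}\label{prop:absolute}
The group $\Gamma$ is commensurable with $\Sp(2r,\cO_k)$.
\end{proposition}

\begin{proof}
Choose a ray $c$, a nonzero $f\in D_c$, and a wide cylinder. Put $z=\hat\gamma$ and choose $a\neq0$ with $az^2\in\cN$. By Proposition~\ref{prop:field} and Lemma~\ref{lem:D}, the elements $a(z+tf)^2$, $at\,zf$ and $at^2f^2$ lie in $\cN$ for all $t\in k$. Thus $kz\subset H(f)$, and every vector in the isotropic plane $\Pi=kz+kf$ has a nonzero multiple of its square in $\cU$.

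We claim that $H(f)=f^\perp$. For $g\in\Sp(V)$ put
\[
w_g=\pair{gz,f}\,gf-\pair{gf,f}\,gz\ \in\ g\Pi\cap f^\perp.
\]
If $g\in\Gamma$, then $bw_g^2\in\cU$ for some $b\neq0$. If also $\pair{z,w_g}\neq0$, then Lemma~\ref{lem:unip}(2), applied to $kz\subset H(f)$, gives $kw_g\subset H(f)$.

Suppose that these vectors $w_g$ all lie in the kernel of a nonzero functional $\lambda$ on $f^\perp$. Then $\pair{z,w_g}\lambda(w_g)$ vanishes on $\Gamma$. Since $\Gamma$ is Zariski dense in $\Sp(V)$ \cite{Fil17}, it vanishes identically. But every vector in $f^\perp\setminus kf$ lies in an isotropic plane not contained in $f^\perp$, and so is proportional to some $w_g$. This is a contradiction, and the claim follows.

Choose $f'\in\Gamma f$ with $\pair{f,f'}\neq0$. Then $H(f')=f'^\perp$ as well. Extend $f$ and a multiple of $f'$ to a symplectic basis of $V$. The root spaces of $\mathfrak{sp}(V)$ are the lines $k\,uv$, where $u$ and $v$ are orthogonal basis vectors, possibly equal. Those involving $f$ or $f'$ lie in $\cU$.

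Let $u,v$ be two of the remaining basis vectors, with $\pair{u,v}=0$. Then $kf\subset H(u)$. The element $f'v\in\cU$ annihilates $u$ and takes $f$ to a nonzero multiple of $v$. By Lemma~\ref{lem:unip}(2), we get $kv\subset H(u)$.

So every root space lies in $\cU$. Hence, for some integer $n\geq1$, the group $\Gamma$ contains the points of every root subgroup with coordinate in $n\cO_k$. Since $r\geq2$, a theorem of Tits \cite{Tits} says that these generate a subgroup of finite index in $\Sp(2r,\cO_k)$. Finally, $\Gamma$ preserves an $\cO_k$-lattice in $V$, so it is commensurable with $\Sp(2r,\cO_k)$.
\end{proof}

\subsection{Relative monodromy}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:absolute}, it remains to show that $U=\Gamma_T\cap\Hom(V,K)$ spans $\Hom(V,K)$ over $\Q$. The span is stable under precomposition with the algebra $\Q[\Gamma]$, which equals $\End_k(V)$. So it is $\Hom(V,K')$ for some $k$-subspace $K'\subset K$.

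Suppose that $K'\neq K$, and choose a nonzero functional $\lambda$ on $K$ that vanishes on $K'$. Then $U$ acts trivially on $T/\ker\lambda$, which is therefore an extension of $\Gamma$-modules
\[
0\longrightarrow k\longrightarrow T/\ker\lambda\longrightarrow V\longrightarrow0.
\]
An irreducible lattice in a semisimple group of real rank at least two has vanishing first cohomology in every finite-dimensional real representation \cite[Chapter IX]{Mar}. So the extension splits over $\R$, and $\lambda$ extends to a $\Gamma_T$-invariant functional on $T_\R$.

The formula $(x,y)\mapsto(\lambda(x),\lambda(y))$ now defines an $\SL_2(\R)$-equivariant map from $\cM$ to $\R^2$. It is nonzero almost everywhere. The unit-area locus of $\cM$ carries a finite invariant measure in the Lebesgue class \cite{EM,EMM}. Its pushforward is a finite nonzero $\SL_2(\R)$-invariant measure on $\R^2\setminus\{0\}$, and no such measure exists. Hence $K'=K$.
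\end{proof}

\subsection{Corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:covers}]
Since $k$ has a real place and $r\geq2$, every arithmetic subgroup of $\Sp(V)$ is a congruence subgroup \cite{BMS}. This proves (1).

Let $\mathbb A$ be the ring of finite adeles of $k$, and let $\overline\Gamma$ be the closure of $\Gamma$ in $\Sp(V\otimes_k\mathbb A)$. By (1) and strong approximation, $\overline\Gamma$ is compact and open, and $\overline\Gamma\cap\Sp(V)=\Gamma$.

Suppose that $\alpha$ and $\beta$ are equivalent modulo every $d$. By compactness, $\beta=\bar g\alpha$ for some $\bar g\in\overline\Gamma$. We may assume that both classes are nonzero. Choose $g\in\Sp(V)$ with $g\alpha=\beta$, and let $S$ be the stabilizer of $\alpha$. It is a semidirect product of $\Sp_{2r-2}$ with a unipotent group, so $S(k)$ is dense in $S(\mathbb A)$. The open set $g^{-1}\overline\Gamma\cap S(\mathbb A)$ contains $g^{-1}\bar g$, so it contains some $s\in S(k)$. Then $gs\in\Gamma$ takes $\alpha$ to $\beta$. The converse is clear.
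\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:periods}]
Fix $A>0$. The classes of area $A$ in $T_\C$ form a single orbit of $\bG(\R)$. The realized ones form a nonempty, open, $\Gamma_T$-invariant subset.

If $k\neq\Q$, every subgroup of finite index in $\cO_k$ is dense in $\R$. By Theorem~\ref{thm:main}, the closure of $\Gamma_T$ in $\bG(\R)$ then contains all root subgroups and $\Hom(V,K)_\R$. So $\Gamma_T$ is dense in $\bG(\R)$, and the invariant open set is the entire orbit.

If $k=\Q$, the classes of area $A$ in $V_\C$ form the homogeneous space $\Sp(2r,\R)/\Sp(2r-2,\R)$. The group $\Gamma$ is a lattice and the stabilizer is noncompact, so $\Gamma$ acts ergodically by Moore's theorem. A nonempty open invariant subset therefore has full measure.
\end{proof}

\end{document}
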